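# The quadratic growth conjecture for recurrent locally compact groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Guivarc'h and Keane: a locally compact second countable group carries an adapted recurrent random walk if and only if it has at most quadratic growth. No regularity, symmetry or moment assumption is made on the walk. More generally, for every $r\in(1,\infty)$, the group carries an adapted $r$-parabolic measure if and only if its growth has degree at most $r$. We deduce Pólya's recurrence criterion for all adapted walks with finite second moment on all compactly generated groups.

## 1. Introduction

Throughout, $G$ is a locally compact second countable group with left Haar measure $m$. A probability measure $\mu$ on $G$ is *adapted* if its support generates a dense subgroup. It is *recurrent* if the product $g_n\cdots g_1$ of independent elements of law $\mu$ almost surely visits every neighbourhood of $e$ infinitely often. The group is *recurrent* if it carries an adapted recurrent measure. It has *growth of degree at most $r$* if $m(U^n)=O(n^r)$ for every compact neighbourhood $U$ of $e$.

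Following a question of Kesten on countable groups, Guivarc'h and Keane [GK] stated the *quadratic growth conjecture* in the 1970s: $G$ is recurrent if and only if it has growth of degree at most two.

### Previous results

The "if" direction is known. The "only if" direction was proved for the following classes; see [GR, §1] for the history and further references.

- Compactly generated nilpotent groups (Guivarc'h–Keane).
- Connected groups (Baldi [Ba]).
- Finitely generated groups (Varopoulos, see [VSC]).
- $p$-adic Lie groups, and totally disconnected groups already known to have polynomial growth (Raja).
- Real Lie groups, and closed subgroups of finite products of linear groups over local fields (Guivarc'h–Raja [GR]).

It was also known for quasi-transitive walks on graphs [Wo], and under the stronger hypothesis of Harris recurrence [GR], which forces $\mu$ to be spread out. Every recurrent group was known to be amenable [GKR] and to have only unimodular closed subgroups [GR].

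To my knowledge, the general case has remained open. The difficulty lies in singular measures, such as a finitely supported measure generating a dense subgroup. These can behave very differently from spread-out measures. For instance, Bénard and Frisch [BF] recently showed that they violate the Choquet–Deny theorem on many nilpotent Lie groups.

### New results

**Theorem A.** *A locally compact second countable group is recurrent if and only if it has growth of degree at most two.*

In particular, closed subgroups of recurrent groups are recurrent.

Theorem A comes from the case $r=2$ of a result that is sharp for every exponent. Put $T_sf(x)=f(sx)$ and
$$\mathcal E_r(f)=\int_G\|T_sf-f\|_r^r\,d\mu(s).$$
Call $\mu$ *$r$-parabolic* if, for each compact $Q\subset G$, there are functions $f\in L^r(G)$ with $0\le f\le1$, $f=1$ on $Q$, and $\mathcal E_r(f)$ arbitrarily small.

**Theorem B.** *For $1<r<\infty$, the following are equivalent.*

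1. *$G$ carries an adapted $r$-parabolic probability measure.*
2. *$G$ has property $(P_r)$: there are a dense subgroup $H$ and functions $\varphi_n\in L^r(G)$, with $0\le\varphi_n\le1$, equal to $1$ on any given compact set for large $n$, such that $\|T_s\varphi_n-\varphi_n\|_r\to0$ for every $s\in H$.*
3. *$G$ has growth of degree at most $r$.*

*The measure in (1) can be taken symmetric. If $G$ is compactly generated and (3) holds, every probability measure with finite $r$-th moment for the word length is $r$-parabolic.*

For finitely generated groups Theorem B is classical; see for instance [Ma]. Finally, call $\mu$ *centred* if $\int\chi\,d\mu=0$ for every continuous homomorphism $\chi:G\to\mathbb R$.

**Theorem C.** *Let $G$ be compactly generated, and let $\mu$ be adapted with finite second moment. Then $\mu$ is recurrent if and only if $\mu$ is centred and $G$ has growth of degree at most two.*

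In each theorem, the new part is that the growth bound is necessary. The proofs use none of the earlier cases of the conjecture.

### The method

The method has a parallel in Bruère's recurrence criterion for singular walks on algebraic homogeneous spaces of semisimple groups [Br]. She reduces to a bundle over a compact base whose structure group $\mathbb R^d$ *commutes with the walk*. She then does Fourier analysis along the structure group, which requires no smoothness of $\mu$. The dimension of that group and the drift of a cocycle decide recurrence.

We work on $G$ itself. The commuting group is now $G$, acting by right translations.

- In §4, a Sobolev inequality along right translations replaces Fourier analysis. We apply it to the energy density of a nonlinear equilibrium potential of the left action. This is the main step, and it uses no structure theory. It gives a polynomial volume bound.
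- In §§5–6, structure theory turns the walk into a nilpotent cocycle over a compact group. This plays the role of the Iwasawa cocycle in [Br] and gives the sharp exponent.
- In §7, recurrence in Theorem C follows, as in [Br], from a central limit theorem and the Conze–Schmidt theorem.

## 2. Quoted results

When $G$ is compactly generated, $S$ denotes a compact symmetric generating neighbourhood of $e$. We write $|g|$ for the word length and $V(n)=m(S^n)$. Functions are real valued, and $r'=r/(r-1)$.

**(F1)** An adapted $\mu$ is either recurrent, or satisfies $\sum_n\mu^{*n}(Q)<\infty$ for every compact $Q$ [GKR], [GR, §2.1].

**(F2)** The growth function $V'$ of a quotient, or of a compactly generated closed subgroup, satisfies $V'(n)\le CV(Cn)$. The reverse inequality also holds for quotients by compact normal subgroups and for closed cocompact subgroups. The latter are compactly generated. See [Gu].

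**(F3)** A connected, locally finite, vertex-transitive graph whose balls have size at most $n^a$ for infinitely many radii $n$ has polynomial growth [Wo, Theorem 5.11], [TT1].

**(F4)** A compactly generated totally disconnected group of polynomial growth has a compact open normal subgroup with virtually nilpotent quotient (Gromov, Trofimov, Losert; see [Tr], [Lo1]).

**(F5)** A compactly generated solvable locally compact group has polynomial or exponential growth [Gu].

**(F6)** Let $G$ be compactly generated of polynomial growth. There are a simply connected nilpotent Lie group $N$, a compact group $K$ of automorphisms of $N$, and a continuous proper homomorphism $j:G\to L=K\ltimes N$ whose image is cocompact and projects densely to $K$ (Losert [Lo2]; see also [TT2, Theorem 3.16]). Moreover $V(n)\asymp n^d$, where $d=\sum_i i\dim(\mathfrak n_i/\mathfrak n_{i+1})$ and $(\mathfrak n_i)$ is the lower central series of the Lie algebra $\mathfrak n$ of $N$ [Gu].

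**(F7)** With $N$ and $d$ as above, let $X_1,\dots,X_\nu$ be right-invariant vector fields generating $\mathfrak n$. Let $h_t$ be the heat kernel of $\sum X_i^2$. It is a smooth probability density with $\partial_th_t=\sum X_i^2h_t$, and
$$\|X_{i_1}\cdots X_{i_k}h_t\|_b\le C_{k,b}\,t^{-\frac k2-\frac d2(1-\frac1b)}\qquad(t\ge1,\ k\ge 0,\ 1\le b<\infty).$$
This is the integrated form of the Gaussian estimates in [VSC, Chapter IV].

**(F8)** Let $f$ be an $\mathbb R^d$-valued function, $d\le2$, on an invertible ergodic probability-preserving system, with Birkhoff sums $f_n$. If $f_n/\sqrt n$ converges in law to a centred, possibly degenerate, Gaussian, then $\liminf|f_n|=0$ almost surely (Conze [Co], Schmidt [Sc]).

## 3. Recurrence and energy

The following criterion is standard, in the spirit of [BLP].

**Lemma 1.** *A recurrent measure is $2$-parabolic. A symmetric, adapted, $2$-parabolic measure is recurrent.*

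*Proof.* Let $P=\int T_s\,d\mu(s)$, a contraction of every $L^b(G)$. For $0<t<1$,
$$\langle(1-tP)f,f\rangle=(1-t)\|f\|_2^2+\tfrac t2\,\mathcal E_2(f).$$

Suppose $\mu$ is recurrent, and let $U$ be open and relatively compact. Let $\tau(x)$ and $\tau^+(x)$ be the first times $n\ge0$ and $n\ge1$, respectively, at which $g_n\cdots g_1x\in U$. Put $f_t(x)=\mathbb E\,t^{\tau(x)}$. Then $0\le f_t\le1$ and $f_t\le\sum_nt^nP^n1_U\in L^2$. Also $f_t=1$ on $U$, and $f_t=tPf_t$ off $U$. Hence
$$\tfrac t2\,\mathcal E_2(f_t)\le\int_U\big(1-\mathbb E\,t^{\tau^+(x)}\big)\,dm(x).$$
For $x\in U$, the set $Ux^{-1}$ is a neighbourhood of $e$, so $\tau^+(x)<\infty$ almost surely. The right side therefore tends to $0$ as $t\to1$.

Now suppose $\mu$ is symmetric, so that $1-tP$ is a positive invertible operator. Let $Q$ be compact with $m(Q)>0$, and let $f\in L^2$ equal $1$ on $Q$. By Cauchy–Schwarz,
$$m(Q)^2\le\langle1_Q,(1-tP)^{-1}1_Q\rangle\,\langle(1-tP)f,f\rangle.$$
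The first factor is at most $m(Q)\sum_n\mu^{*n}(QQ^{-1})$. If $\mu$ is not recurrent, this is finite by (F1). Letting $t\to1$ then bounds $\mathcal E_2(f)$ away from zero. ∎

**Lemma 2.** *If $G$ carries an adapted $r$-parabolic measure, it has $(P_r)$. Property $(P_r)$ passes to open subgroups.*

*Proof.* Take increasing compact sets $Q_n$ whose interiors cover $G$. Choose $\varphi_n\in L^r$ with $0\le\varphi_n\le1$, $\varphi_n=1$ on $Q_n$, and $\mathcal E_r(\varphi_n)\le2^{-n}$. The set
$$H=\{s:\|T_s\varphi_n-\varphi_n\|_r\to0\}$$
is a subgroup, because the $T_s$ are isometries. It has full $\mu$-measure, because $\sum_n\mathcal E_r(\varphi_n)<\infty$. Since $\mu$ is adapted, $H$ is dense.

For an open subgroup $G'$, use $H\cap G'$ and the restrictions of the $\varphi_n$ to $G'$. ∎

## 4. The main estimate

In this section $G$ is compactly generated.

**Proposition 3.** *If $G$ has $(P_r)$, then $G$ is unimodular, and $\liminf V(n)/n^a=0$ for every $a>r^2(r+1)$.*

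Put
$$R_gf(x)=f(xg),\qquad A_n=\frac1{V(n)}\int_{S^n}R_g\,dm(g),\qquad A=A_1.$$
These operators commute with every $T_s$. If $G$ is unimodular, each $R_g$ is an isometry of every $L^b$, and each $A_n$ is a symmetric contraction.

### 4.1. A Sobolev inequality along right translations

This is a variant of the averaging argument of Coulhon and Saloff-Coste [CS].

**Lemma 4.** *Let $G$ be unimodular, with $V(n)\ge cn^a$ for some $c>0$ and all $n\ge1$. Let $1\le p<q<\infty$ satisfy $a(1/p-1/q)>1$. For $w\in L^p(G)$, put $W(x)=\|w\|_{L^p(xS)}$. Then*
$$\|W\|_q\le C\sup_{g\in S}\|R_gw-w\|_p,$$
*with $C$ independent of $w$.*

*Proof.* Let $\omega$ be the supremum on the right, and let $\gamma=1/p-1/q$. Put $f(x)=\|w\|_{L^p(xS^2)}$. Then $f\in L^p$. Also $W\le Af$, since $xS\subset xhS^2$ for $h\in S$.

For $g\in S$, the reverse triangle inequality and the substitution $y=xh$ give
$$\|R_gf-f\|_p^p\le\int_{S^2}\|R_{h^{-1}gh}w-w\|_p^p\,dm(h)\le m(S^2)(5\omega)^p.$$
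Consequently $\|f-A_nf\|_p\le Cn\omega$.

By Hölder's inequality, $\|A_n\|_{p\to\infty}\le V(n)^{-1/p}$, and so $\|A_n\|_{p\to q}\le V(n)^{-\gamma}$. Set $f_k=A_1A_2A_4\cdots A_{2^k}f$. Then $f_0=Af$ and $\|f_k\|_q\to0$. Moreover
$$\|f_k-f_{k+1}\|_q\le\|A_{2^k}(f-A_{2^{k+1}}f)\|_q\le C\,2^{k(1-a\gamma)}\omega.$$
Summing over $k\ge0$ gives $\|Af\|_q\le C\omega$. ∎

### 4.2. Proof of Proposition 3

Let $H$ and $\varphi_n$ be given by $(P_r)$. Set
$$p=r+1>2,\qquad q=(p-1)r'=\frac{r^2}{r-1},\qquad\text{so that}\quad\frac1p-\frac1q=\frac1{r^2(r+1)}.$$
For recurrence, the exponents are $r=2$, $p=3$, $q=4$.

By density of $H$ and compactness, there is a finite set $F\subset H$ such that
$$S^3\subset\bigcup_{s\in F}s^{-1}S.\tag{1}$$
For $\varepsilon>0$, define
$$Df(x)=\Big(\big(f(sx)-f(x)\big)_{s\in F},\ \varepsilon f(x)\Big)\in\mathbb R^F\times\mathbb R.$$
Give the target its $\ell^p$ norm $|\cdot|$, and write $\|Df\|_b$ for the $L^b$ norm of $|Df|$. The operator $D$ commutes with right translations. **All constants below are independent of $\varepsilon$.**

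**Step 0: the equilibrium potential.** The norm $\|Df\|_p$ is equivalent to $\|f\|_p$. It therefore attains its minimum on the closed convex set
$$\{f\in L^p:\ f\ge1\text{ a.e. on }S\}.$$
Let $u$ be a minimiser. After truncation, we may assume $0\le u\le1$ and $u=1$ on $S$. Put
$$w=|Du|,\qquad\kappa=\|w\|_p^p>0,\qquad\eta=\int_{S^3}(1-u)\,dm.$$

By minimality and homogeneity, for $v\in L^p$ and $\delta\ge0$,
$$v\ge1-\delta\text{ a.e. on }S\quad\Longrightarrow\quad\|Dv\|_p^p\ge(1-\delta)_+^p\,\kappa\ge(1-p\delta)\kappa.\tag{2}$$
By (1), for $x\in S^3$ there is $s\in F$ with $u(sx)=1$. Thus $1-u\le w$ on $S^3$, and
$$\eta\le\int_{S^3}w\,dm.\tag{3}$$

**Step 1: unimodularity.** Since $p>r$ and $0\le\varphi_n\le1$, for large $n$ we have
$$\kappa\le\sum_{s\in F}\|T_s\varphi_n-\varphi_n\|_r^r+\varepsilon^p\|\varphi_n\|_r^r.$$
So $\kappa\to0$ as $\varepsilon\to0$. By (3) and Hölder's inequality, $\eta\to0$ too.

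Suppose $G$ is not unimodular. Then there are $\theta<1$ and a compact set $U\subset S^2$ of positive measure such that $R_h$ multiplies $L^p$ norms by at most $\theta$ for all $h\in U$. The function $v=m(U)^{-1}\int_UR_hu\,dm(h)$ satisfies $\|Dv\|_p^p\le\theta^p\kappa$, and $v\ge1-\eta/m(U)$ on $S$. By (2), $\theta^p\ge1-p\eta/m(U)$. This fails for small $\varepsilon$, so $G$ is unimodular.

Now suppose, for a contradiction, that $V(n)\ge cn^a$ for all $n\ge1$, with $c>0$ and $a>r^2(r+1)$. Put
$$W(x)=\|w\|_{L^p(xS)},\qquad M=\|W\|_q.$$
The function $W$ is nonzero and lies in $L^p\cap L^\infty$, so $0<M<\infty$.

**Step 2: right translates of $u$ are close to $u$.** This step is analogous to the difference-quotient method in elliptic regularity.

Let $g\in S$ and $v=R_gAu$. Then $\|Dv\|_p^p\le\kappa$. For $x\in S$ we have $xgS\subset S^3$, so $v(x)\ge1-\eta/m(S)$. The same lower bound holds for $(u+v)/2$. Clarkson's inequality for $p\ge2$, together with (2), gives
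$$\Big\|D\frac{u-v}2\Big\|_p^p\le\frac{\|Du\|_p^p+\|Dv\|_p^p}2-\Big\|D\frac{u+v}2\Big\|_p^p\le\frac{p\,\eta\,\kappa}{m(S)}.$$
Apply this for $g$ and for $e$, and use the identity $u-R_gu=(u-R_gAu)+R_g(Au-u)$. We obtain
$$\|R_gw-w\|_p^p\le\|D(R_gu-u)\|_p^p\le C\eta\kappa\qquad(g\in S).$$
Lemma 4 now yields
$$M^p\le C\eta\kappa.\tag{4}$$

**Step 3: a bound for $\eta$.** For each $h\in S$ we have $S^3\subset S^4h$. By (3), unimodularity and Hölder's inequality,
$$m(S)\,\eta\le\int_{S^4}\int_Sw(xh)\,dm(h)\,dm(x)\le C\int_{S^4}W\,dm\le CM.\tag{5}$$

**Step 4: a bound for $\kappa$.** Let $\varphi=\varphi_n$, with $n$ so large that $\varphi=1$ on $S^2$. Then $A\varphi\in L^p$ and $A\varphi=1$ on $S$. By minimality, the function $t\mapsto\|D(u+t(A\varphi-u))\|_p^p$ has nonnegative derivative at $t=0$. Writing $D_i$ for the coordinates of $D$, this says that
$$\kappa\le\int\sum_i|D_iu|^{p-2}D_iu\;D_i(A\varphi)\,dm\le\int w^{p-1}\,|DA\varphi|\,dm.$$
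We have $|DA\varphi|\le A|D\varphi|$, and $A$ is symmetric. Also $A(w^{p-1})\le CW^{p-1}$ by Hölder's inequality. Since $(p-1)r'=q$, it follows that
$$\kappa\le C\int W^{p-1}|D\varphi|\,dm\le CM^{p-1}\|D\varphi\|_r.\tag{6}$$

**Conclusion.** Substituting (5) and (6) into (4) gives $M^p\le CM^p\|D\varphi\|_r$. Dividing by $M^p$,
$$\frac1C\le\sum_{s\in F}\|T_s\varphi_n-\varphi_n\|_r+\varepsilon\|\varphi_n\|_r,$$
where $C$ is independent of $\varepsilon$ and $n$. Letting $\varepsilon\to0$ and then $n\to\infty$ gives a contradiction. ∎

## 5. From a sequence of radii to all radii

We need the Gromov–Losert theorem under a hypothesis along a sequence of radii. For completeness, we derive this form from §2.

**Lemma 5.** *Let $G$ be compactly generated. If, for some $a$, $V(n)\le n^a$ for infinitely many $n$, then $G$ has polynomial growth.*

*Proof.* By (F2), the hypothesis passes, with a possibly larger $a$, to quotients and to compactly generated closed subgroups.

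Let $G^0$ be the identity component. The totally disconnected group $G/G^0$ has the same growth as its Cayley–Abels graph, which is connected, locally finite and vertex-transitive. By (F3) and (F4), $G$ has an open normal subgroup $G_1$ such that $G_1/G^0$ is compact and $G/G_1$ is virtually nilpotent.

The almost connected group $G_1$ has a largest compact normal subgroup, and the quotient by it is a Lie group [MZ]. This subgroup is normal in $G$, and by (F2) we may divide by it. So we may assume that $G$ is a Lie group and that $G/G^0$ is virtually nilpotent.

The quotient of $G^0$ by its solvable radical is compact, since noncompact connected semisimple Lie groups have exponential growth. Let $R\subset G^0$ be the preimage of the centre of this quotient. Then $R$ is closed, solvable and normal in $G$. The group $U=G^0/R$ is compact, connected, semisimple and centreless.

Let $Z$ be the centraliser of $U$ in $G/R$. As $Z\cap U$ is trivial, $Z$ is discrete and embeds in $G/G^0$. As $\operatorname{Out}(U)$ is finite, $ZU$ has finite index in $G/R$. Hence the preimage in $G$ of a finite-index nilpotent subgroup of $Z$ is closed, cocompact and solvable.

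This subgroup inherits the hypothesis, so it does not have exponential growth. By (F5) it has polynomial growth, and by (F2) so does $G$. ∎

## 6. The sharp exponent

**Proposition 6.** *Let $G$ be compactly generated with $V(n)\asymp n^d$. If $G$ has $(P_r)$, then $d\le r$.*

Suppose that $d>r$. Take $j:G\to L=K\ltimes N$ as in (F6), and $H,\varphi_n$ as in $(P_r)$. For a function $\Phi$ on $L$ and $s\in G$, write $T_s\Phi(x)=\Phi(j(s)x)$.

### 6.1. Reduction to a cocycle

Choose a nonnegative $\beta\in C_c(L)$ with $\int_G\beta(j(g)^{-1}x)\,dm(g)=1$ for all $x\in L$. To get one, take a nonnegative $\beta_0\in C_c(L)$ that is positive on a compact set meeting every left $j(G)$-orbit. Then divide $\beta_0$ by the corresponding integral, which is continuous, positive and left $j(G)$-invariant.

For $\varphi\in L^r(G)$, define
$$\tilde\varphi(x)=\int_G\varphi(g)\,\beta(j(g)^{-1}x)\,dm(g).$$
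This map commutes with each $T_s$. By Jensen's inequality, $\|\tilde\varphi\|_r^r\le\|\beta\|_1\|\varphi\|_r^r$. So the functions $\Phi_n=\tilde\varphi_n\in L^r(L)$ satisfy $0\le\Phi_n\le1$, tend to $1$ pointwise, and
$$\|T_s\Phi_n-\Phi_n\|_r\to0\qquad(s\in H).\tag{7}$$

Write elements of $L$ as $ky$, with $k\in K$ and $y\in N$. The Haar measure is $dk\,dy$, with $dk$ a probability. If $j(s)=k_sy_s$, then
$$j(s)\,ky=(k_sk)\,\big(\sigma(s,k)y\big),\qquad\text{where }\ \sigma(s,k)=k^{-1}y_sk\in N.$$
Let $\pi:N\to N/[N,N]=\mathbb R^\nu$ be the projection. The group $K$ acts linearly on $\mathbb R^\nu$. The abelianised cocycle is
$$c(s,k)=\pi(\sigma(s,k))=k^{-1}\cdot\pi(y_s).$$

### 6.2. Correctors

We use correctors, as in homogenisation theory. They will lie in finite-dimensional representations of $K$, so no spectral gap is needed.

Let $\mathcal A$ be the algebra of continuous functions on $K$ whose left translates span a finite-dimensional space. It contains the coordinates of each $c(s,\cdot)$. Put $\tau_sf(k)=f(k_sk)$.

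A *field* is a finitely supported family $\chi=(\chi_s)_{s\in H}$ of elements of $\mathcal A$. Define
$$\partial\chi=\sum_s(\tau_s\chi_s-\chi_s)\in\mathcal A,\qquad J\chi=\sum_s(\tau_s\chi_s)\,c(s,\cdot)\in\mathcal A^\nu.$$

**Lemma 7.**

(a) *Every $f\in\mathcal A$ of mean zero equals $\partial\chi$ for some field $\chi$.*

(b) *Every vector of $\mathbb R^\nu$ equals $\int_KJ\chi\,dk$ for some field $\chi$ with $\partial\chi=0$.*

*Proof.* (a) Let $E$ be the span of the left translates of $f$, with the inner product of $L^2(K)$. An element of $E$ orthogonal to $(\tau_s-1)E$ for all $s\in H$ is fixed by these $\tau_s$. It is constant, since $\{k_s:s\in H\}$ is dense in $K$. It has mean zero, so it vanishes. Thus $E=\sum_{s\in H}(\tau_s-1)E$.

(b) Otherwise there is a nonzero linear form $\ell$ on $\mathbb R^\nu$ such that $\int\ell(J\chi)\,dk=0$ whenever $\partial\chi=0$. Let
$$E=\{k\mapsto\ell(k^{-1}\cdot v):v\in\mathbb R^\nu\}.$$
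This space is finite-dimensional, is invariant under left translations, and contains every $\ell(c(s,\cdot))$.

On $E$-valued fields, the linear form $\chi\mapsto\int\ell(J\chi)\,dk$ factors through $\partial$. It therefore equals $\langle\partial\chi,\psi\rangle$ for some $\psi\in E$. Taking a field supported at a single $s\in H$, we find
$$\langle\tau_sf,\ell(c(s,\cdot))\rangle=\langle\tau_sf-f,\psi\rangle=\langle\tau_sf,\psi-\tau_s\psi\rangle\qquad(f\in E).$$
Hence $\ell(c(s,k))=\psi(k)-\psi(k_sk)$.

It follows that the continuous function $ky\mapsto\psi(k)+\ell(\pi(y))$ on $L$ is left invariant under $j(H)$, and hence under $j(G)$. By cocompactness it is bounded. This contradicts $\ell\neq0$. ∎

Let $e_1,\dots,e_\nu$ be the standard basis, and let $J_l$ be the coordinates of $J$. By Lemma 7, we can fix fields $\chi^i$ and $\xi^{il}$, for $1\le i,l\le\nu$, with
$$\partial\chi^i=0,\qquad\int_KJ\chi^i\,dk=e_i,\qquad\partial\xi^{il}=J_l\chi^i-\delta_{il}.\tag{8}$$
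Let $F\subset H$ be a finite set containing their supports, and put
$$\mathsf e(\Phi)=\sum_{s\in F}\|T_s\Phi-\Phi\|_r.$$

### 6.3. Derivatives on $N$ as discrete divergences

Choose $X_1,\dots,X_\nu\in\mathfrak n$ with $\pi(\exp tX_i)=te_i$. They generate $\mathfrak n$. View them as right-invariant fields, $X_if(y)=\frac d{dt}f(\exp(tX_i)y)|_{t=0}$. Write
$$\|\nabla f\|_b=\sum_i\|X_if\|_b,\qquad\|\nabla^2f\|_b=\sum_{i,l}\|X_iX_lf\|_b.$$
Below, $f$ is smooth, and $f$, $X_if$ and $X_iX_lf$ lie in $L^1\cap L^{r'}$.

For $z$ in a fixed compact subset of $N$, we have
$$\|f(z\,\cdot)-f\|_1\le C\|\nabla f\|_1,\qquad\Big\|f(z\,\cdot)-f-\sum_i\pi_i(z)X_if\Big\|_1\le C\|\nabla^2f\|_1.\tag{9}$$
Indeed, by Chow's theorem, $z$ is a product of boundedly many factors $\exp(tX_i)$ with $|t|\le1$. For one factor, both bounds follow from Taylor's formula. Telescoping gives the first bound for $z$. For the second, each term of the telescoping sum is a left translate of $tX_if$, up to an error $O(\|\nabla^2f\|_1)$. The first bound, applied to $X_if$, removes the translation at the same cost. Finally, the vectors $te_i$ add up to $\pi(z)$.

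For a field $\chi$, define a function on $L$ by
$$\operatorname{Div}(\chi,f)=\sum_s(T_s-1)(\chi_s\otimes f).$$
Its value at $ky$ is
$$\partial\chi(k)\,f(y)+\sum_s\chi_s(k_sk)\big(f(\sigma(s,k)y)-f(y)\big).$$
By (8) and (9), with errors measured in $L^1(L)$,
$$\operatorname{Div}(\chi^i,f)=\sum_lJ_l\chi^i\otimes X_lf+O(\|\nabla^2f\|_1),$$
$$\operatorname{Div}(\xi^{il},X_lf)=(J_l\chi^i-\delta_{il})\otimes X_lf+O(\|\nabla^2f\|_1).$$
Subtracting gives
$$1\otimes X_if=\operatorname{Div}(\chi^i,f)-\sum_l\operatorname{Div}(\xi^{il},X_lf)+O(\|\nabla^2f\|_1).$$

Integrate this against $\Phi\in L^r(L)$ with $0\le\Phi\le1$, and move the translations onto $\Phi$. Since $\|T_{s^{-1}}\Phi-\Phi\|_r=\|T_s\Phi-\Phi\|_r$, we get
$$\Big|\int_L\Phi\cdot(1\otimes X_if)\Big|\le C\,\mathsf e(\Phi)\big(\|f\|_{r'}+\|\nabla f\|_{r'}\big)+C\|\nabla^2f\|_1.\tag{10}$$
The constant is independent of $\Phi$ and $f$.

### 6.4. End of the proof of Proposition 6

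Put $\alpha_n(t)=\int_L\Phi_n\cdot(1\otimes h_t)$. Apply (10) with $f=X_ih_t$, and sum over $i$. By (F7), for $t\ge1$,
$$|\alpha_n'(t)|\le C\,\mathsf e(\Phi_n)\,t^{-\frac12-\frac d{2r}}+C\,t^{-3/2}.$$
Because $d>r$, both terms are integrable on $[1,\infty)$. Also $\alpha_n(t)\le\|\Phi_n\|_r\|h_t\|_{r'}\to0$ as $t\to\infty$. Hence
$$\alpha_n(t)\le C\,\mathsf e(\Phi_n)+Ct^{-1/2}\qquad(t\ge1).$$

Fix $t$ and let $n\to\infty$. Then $\alpha_n(t)\to1$ by dominated convergence, and $\mathsf e(\Phi_n)\to0$ by (7). So $1\le Ct^{-1/2}$ for every $t\ge1$, which is absurd. ∎

## 7. Proofs of the theorems

### Proof of Theorem B

The implication (1)⇒(2) is Lemma 2.

**(2)⇒(3).** A compact neighbourhood of $e$ generates an open subgroup, which has $(P_r)$ by Lemma 2. This subgroup has polynomial growth by Proposition 3 and Lemma 5. Its degree is at most $r$ by (F6) and Proposition 6.

**(3)⇒(1).** First let $G$ be compactly generated, with $V(n)=O(n^r)$. For $R\ge3$, define
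$$f_R(x)=\begin{cases}1,&|x|\le R,\\ 2-\log|x|/\log R,&R\le|x|\le R^2,\\ 0,&|x|\ge R^2.\end{cases}$$
For $s\in S$, the function $|T_sf_R-f_R|$ is supported in $\{R-1\le|x|\le R^2+1\}$, where it is at most $C/(|x|\log R)$. Summing over $O(\log R)$ dyadic shells gives
$$\sup_{s\in S}\|T_sf_R-f_R\|_r^r\le C(\log R)^{1-r}.\tag{11}$$
By the triangle inequality, $\mathcal E_r(f_R)\le C(\log R)^{1-r}\int|s|^r\,d\mu(s)$. So every measure with finite $r$-th moment is $r$-parabolic.

For general $G$, take increasing compact symmetric neighbourhoods $S_n$ of $e$ whose interiors cover $G$. Apply (11) in the open subgroup generated by $S_n$, and extend by zero. This gives $f_n\in L^r(G)$ with $0\le f_n\le1$, $f_n=1$ on $S_n$, and
$$\sup_{s\in S_n}\|T_sf_n-f_n\|_r^r\le2^{-n}.$$

Let $\mu_k$ be the symmetrisation of normalised Haar measure on $S_k$. Choose $a_k>0$ with $\sum a_k=1$ and $a_k(2\|f_n\|_r)^r\le2^{-k}$ whenever $n<k$. Then $\mu=\sum a_k\mu_k$ is symmetric and adapted, and $\mathcal E_r(f_n)\le2^{1-n}$. ∎

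### Proof of Theorem A

An adapted recurrent measure is $2$-parabolic by Lemma 1. So a recurrent group has growth of degree at most two, by Theorem B.

Conversely, if $G$ has growth of degree at most two, Theorem B provides a symmetric adapted $2$-parabolic measure. It is recurrent by Lemma 1. ∎

### Proof of Theorem C

If $\mu$ is recurrent, the growth bound is Theorem A, and $\mu$ is centred by the law of large numbers.

Conversely, assume both conditions, and apply (F6). A nonabelian $N$ has $d\ge4$, so $N=\mathbb R^d$ with $d\le2$. For a $K$-invariant inner product, $G$ acts properly on $\mathbb R^d$ by isometries
$$g\cdot v=k_gv+b(g),\qquad|b(g)|\le C|g|.$$

Let $E_0$ be the space of $K$-fixed vectors. The $E_0$-component of $b$ is a homomorphism, so $\int b\,d\mu\in E_0^\perp$ because $\mu$ is centred. By strict convexity and adaptedness, the operator $\int k_g\,d\mu(g)$ fixes no nonzero vector of $E_0^\perp$. Therefore the affine map $v\mapsto\int g\cdot v\,d\mu(g)$ has a fixed point. Taking that point as the origin, we may assume that $\int b\,d\mu=0$.

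On $K\times G^{\mathbb Z}$, with measure $dk\otimes\mu^{\otimes\mathbb Z}$, consider the transformation
$$(k,(g_i))\mapsto(kk_{g_1},(g_{i+1})).$$
It is invertible and measure-preserving. It is ergodic by Kakutani's random ergodic theorem, because the image of $\mu$ in $K$ is adapted.

The Birkhoff sums of the function $k\,b(g_1)$ are $k\,b(g_1\cdots g_n)$. They form a square-integrable martingale with stationary ergodic increments. They therefore satisfy the Billingsley–Ibragimov central limit theorem [Bi]. By (F8), $\liminf|b(g_1\cdots g_n)|=0$ almost surely.

Thus $\sum_n\mu^{*n}(Q)=\infty$ for the compact set $Q=\{g:|b(g)|\le1\}$. By (F1), $\mu$ is recurrent. ∎
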